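\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}{Question}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\lay}{\operatorname{lay}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ser}{\mathbin{;}}
\newcommand{\para}{\mathbin{\|}}

\title{Peeling the Onion at an Additive Cost:\\ Optimal Spanning-Tree Embeddings of $k$-Outerplanar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chang, Conroy, Eliot, Le, and Vinayak~\cite{CCELV26} recently proved that $k$-outerplanar graphs embed into random trees with expected distortion $O(k^c)$, for a large unspecified constant $c$. We prove the bound $O(k)$, which matches the known lower bound. Our trees are spanning trees of the input graph, for which the best bound in terms of $k$ was exponential. More generally, every weighted plane graph has a random spanning tree in which the expected stretch of each pair is at most a constant times the smaller of its two layer numbers.

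We also determine which minor-closed families embed into random trees with bounded distortion. They are exactly the families that exclude some series-parallel graph, and spanning trees suffice for all of them.
\end{abstract}

\section{Introduction}

Let $G$ be a connected graph with positive edge weights. An \emph{embedding of $G$ into random trees} is a random weighted tree $T$ with $V(G)\subseteq V(T)$ that never shortens a distance of $G$. It has \emph{distortion} at most $s$ if
\[
\E\, d_T(u,v)\le s\cdot d_G(u,v)\qquad\text{for all }u,v\in V(G).
\]
In the strongest form of the problem $T$ must be a spanning tree of $G$, so that tree paths are paths of the network. For $n$-vertex graphs the optimal distortion is $\Theta(\log n)$~\cite{Bartal96,FRT04}. The same bound for spanning trees was conjectured in~\cite{AKPW95} and is proved in a recent preprint of Hajiaghayi~\cite{Haj26}. The lower bound holds already for the diamond graphs $D_k$, which are series-parallel and require distortion $\Omega(k)$~\cite{GNRS04}. A bound independent of $n$ therefore needs more structure than planarity or bounded treewidth.

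\paragraph{Embedding $k$-outerplanar graphs.}
Outerplanar graphs embed with constant distortion~\cite{GNRS04}. Chekuri, Gupta, Newman, Rabinovich, and Sinclair~\cite{CGNRS06} obtained $2^{O(k)}$ for $k$-outerplanar graphs by removing the layers one at a time and losing a constant factor for each. Emek~\cite{Emek11} obtained an exponential bound with spanning trees. Chang, Conroy, Eliot, Le, and Vinayak~\cite{CCELV26} remove half of the layers at once and reach $O(k^c)$, with trees that are not spanning. Since $D_k$ can be drawn with $k+1$ layers, the distortion is $\Omega(k)$.

Much of this work was motivated by embeddings into $\ell_1$. A recent preprint~\cite{OpenAI26} gives constant $\ell_1$-distortion for all planar graphs, so we concentrate on trees, where the dependence on $k$ cannot be removed.

\begin{question}\label{q:k}
Do $k$-outerplanar graphs embed into random trees with distortion $O(k)$? Can the trees be spanning?
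\end{question}

\paragraph{Embedding other minor-closed families.}
Lee and Sidiropoulos~\cite{LS13} proved that graphs of bounded pathwidth also embed into random trees with bounded distortion. This family and the $k$-outerplanar graphs are incomparable, and the two proofs are quite different. One would like to know what they have in common.

\begin{question}\label{q:char}
Which minor-closed families embed into random trees with bounded distortion?
\end{question}

\subsection{Our Contribution}

We answer both parts of Question~\ref{q:k} positively.

\begin{theorem}\label{thm:main}
Every connected edge-weighted $k$-outerplanar graph has a random spanning tree with distortion $O(k)$.
\end{theorem}

By the diamond graphs this is optimal, even if arbitrary trees are allowed. Theorem~\ref{thm:main} is a special case of a bound that holds pair by pair in every plane graph. Write $\lay(v)$ for the index of the layer containing $v$, the outer face being layer~$1$.

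\begin{theorem}\label{thm:pairs}
There is an absolute constant $c$ such that every connected edge-weighted plane graph $G$ has a random spanning tree $T$ with
\[
\E\, d_T(u,v)\le c\cdot\min\{\lay(u),\lay(v)\}\cdot d_G(u,v)\qquad\text{for all }u,v\in V(G).
\]
\end{theorem}

In particular, the $\mathrm{poly}(k)$ bound of~\cite{CCELV26} for \emph{$k$-shell instances}, in which each relevant pair has one vertex in the first $k$ layers, improves to $O(k)$. A single distribution serves all $k$.

Our second result answers Question~\ref{q:char}: the diamond graphs are the only obstruction.

\begin{theorem}\label{thm:char}
For a minor-closed family $\cG$ the following are equivalent.
\begin{enumerate}
\item[(i)] The connected graphs of $\cG$, with arbitrary positive weights, embed into random spanning trees with bounded distortion.
\item[(ii)] They embed into random trees with bounded distortion.
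\item[(iii)] Some series-parallel graph does not belong to $\cG$.
\end{enumerate}
\end{theorem}

For example, graphs of bounded pathwidth and $K_{2,t}$-minor-free graphs have random spanning trees with bounded distortion. Unlike Theorem~\ref{thm:main}, Theorem~\ref{thm:char} is qualitative. Its proof uses the graph minor theorem and gives no explicit bound. We do not know whether excluding $D_k$ as a minor always gives distortion $O(k)$.

\subsection{Technical Ideas}

\paragraph{Paying once per layer.}
As in~\cite{CCELV26}, we fix a set $S$ of terminals and cut the rest of the graph into clusters whose diameters are proportional to their distance $h$ from $S$. An edge of weight $w$ is cut with probability $O(w/h)$. If a cut edge has a detour of length $O(h)$, then the round \emph{adds} $O(1)$ to its expected stretch, and an uncut edge moves into a cluster with fewer layers. Clusterings of this kind go back to Lipschitz extension~\cite{LN05}, the peeling lemma of~\cite{LS09}, and connected $0$-extension~\cite{EGKRTT14}. From~\cite{CCELV26} we also take the idea of using the stochastic shortcut partition of~\cite{CCCLPP25} to bound the route from a cluster to $S$ in every outcome.

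\paragraph{Why the losses do not multiply.}
In a spanning tree a detour must pass through other clusters, whose own trees stretch it again. If this happens at every level, the distortion is exponential. We prevent it in two steps. First, we fill the holes of the clusters, so that a detour enters and leaves each cluster on its outer face. Second, before recursing we fix a \emph{skeleton}, a random subtree that contains the whole outer face and preserves the distances between \emph{all of its own vertices} up to a constant factor in expectation. A detour then uses only the skeletons of the clusters it visits, and deeper levels do not affect it.

\paragraph{Building the skeleton.}
We repeatedly shortcut a minimal boundary arc that is much longer than the distance between its ends, and brace the removed strip with short columns. Strips and columns come from Klein's subset spanner~\cite{Klein06}. Deleting a random edge from a long ear comes from~\cite{GNRS04}. The additional point here is to choose the columns so that distances between the new vertices are preserved too.

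\paragraph{From faces to excluded minors.}
For Theorem~\ref{thm:char} we use the same clustering, with terminals placed inside copies of a fixed minor. This shows that a minimal family of unbounded distortion is self-similar: any of its graphs can be planted in every branch set of a model of any other. We then show that such a family contains all diamond graphs.

\subsection{Notations and Preliminaries}

Graphs are finite and edge weights $w$ are positive. We write $w(P)$ for the weight of a path $P$. A \emph{cluster} is a vertex set $C$ with $G[C]$ connected, and $\diam(C)$ is the diameter of $G[C]$. An edge is \emph{cut} by a family of disjoint clusters unless both its ends lie in one cluster. To bound the distortion of $T$ by $s$, it suffices to show $\E\,d_T(u,v)\le s\cdot w(uv)$ for all edges $uv$.

In a plane graph $G$, the vertices and edges on the outer face are called \emph{outer}. The layer $L_i$ consists of the outer vertices of $G-(L_1\cup\dots\cup L_{i-1})$, and $G$ is \emph{$k$-outerplanar} if it has at most $k$ layers. Subgraphs inherit the drawing. Passing to a subgraph only enlarges the outer face, so
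\begin{equation}\label{eq:layers}
\lay_H(v)\le \lay_G(v)-1\qquad\text{whenever } v\in V(H)\text{ and }H\subseteq G-L_1 .
\end{equation}

A \emph{model} of a graph $X$ in $G$ consists of disjoint connected \emph{branch sets}, one for each vertex of $X$, with an edge of $G$ between the branch sets of any two adjacent vertices. For a graph $Z$ with two terminals, $Z\ser Z$ and $Z\para Z$ denote the series and parallel compositions of two copies of $Z$. The diamond graph $D_0$ is an edge, and $D_{k+1}=(D_k\ser D_k)\para(D_k\ser D_k)$. \emph{Series-parallel} means treewidth at most two. Every such graph is a minor of a diamond graph, because $D_{k+1}$ contains both compositions of $D_k$ as minors with the same terminals.

We use the following form of the stochastic shortcut partition.

\begin{lemma}[Lemma 6.4 of \cite{CCCLPP25}]\label{lem:shortcut}
For every $r$ there are $\beta_0,\eta\ge1$ with the following property. For every weighted $K_r$-minor-free graph $H$ and every $\Delta>0$, there is a random partition of $V(H)$ into clusters of diameter at most $\Delta$ such that:
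\begin{itemize}
\item each edge $e$ is cut with probability at most $\beta_0\, w(e)/\Delta$;
\item in every outcome, if $d_H(u,v)\le\Delta$, then the clusters of $u$ and $v$ are joined by a path of at most $\eta$ edges in the graph obtained by contracting the clusters.
\end{itemize}
\end{lemma}

\section{The Big Picture}\label{sec:big}

The construction rests on two lemmas, proved in Sections~\ref{sec:clusters} and~\ref{sec:skeleton}.

\begin{lemma}[Clusters]\label{lem:clusters}
There are constants $\kappa=\kappa(r)\geq 1$ and $\beta=\beta(r,\eps)$ with the following property. Let $G$ be connected and $K_r$-minor-free, let $\emptyset\ne S\subseteq V(G)$, and let $0<\eps<1$. Put $h(v)=d_G(v,S)$ and $h(uv)=\max\{h(u),h(v)\}$. There is a random partition of $V(G)\setminus S$ into clusters, with a \emph{parent edge} leaving each cluster, such that:
\begin{enumerate}
\item $\diam(C)\le\eps\, h(v)$ for every cluster $C$ and every $v\in C$.
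\item $h(e)\cdot\Pr[e\text{ is cut}]\le\beta\, w(e)$ for every edge $e$.
\item Following parent edges from the cluster of $v$ leads to a vertex $\rho(v)\in S$ without repeating a cluster. The sum $\lambda(v)$ of the diameters of the clusters and the weights of the parent edges on this \emph{chain} is at most $\kappa\, h(v)$.
\end{enumerate}
\end{lemma}

For $v\in S$ we put $\rho(v)=v$ and $\lambda(v)=0$. Note that $d_G(v,\rho(v))\le\lambda(v)$, and that $\kappa$ does not depend on $\eps$.

\begin{lemma}[Skeleton]\label{lem:skeleton}
Every connected plane graph $G$ has a deterministic vertex set $S$ containing all outer vertices, and a random tree $F\subseteq G$ with $V(F)=S$, such that $\E\,d_F(x,y)\le\alpha\, d_G(x,y)$ for all $x,y\in S$. Here $\alpha=695$.
\end{lemma}

Let $G$ be a connected plane graph. Take $S$ from Lemma~\ref{lem:skeleton} and apply Lemma~\ref{lem:clusters} with $r=5$ and $\eps=1/2$. For a cluster $C$, let $\widehat C$ consist of $C$ and all vertices in bounded faces of $G[C]$. The clusters are disjoint and connected, so any two of the sets $\widehat C$ are nested or disjoint. Call $C$ \emph{outermost} if $\widehat C$ is maximal, and in that case call $\widehat C$ a \emph{filled cluster}.

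\begin{observation}\label{obs:fill}
\begin{enumerate}
\item The filled clusters partition $V(G)\setminus S$ and induce connected subgraphs.
\item If an edge has exactly one end in $\widehat C$, then this end lies in $C$ and is an outer vertex of $G[\widehat C]$.
\item The chain of an outermost cluster visits only outermost clusters.
\end{enumerate}
\end{observation}
\begin{proof}
The set $S$ is connected, avoids $C$, and contains the outer vertices of $G$. It therefore lies in the outer face of $G[C]$ and misses $\widehat C$. A path can leave a bounded face of $G[C]$ only through $C$. This gives the first item. The graphs $G[C]$ and $G[\widehat C]$ have the same outer face, and an edge leaving $\widehat C$ lies in that face. This gives the second. A chain that starts outside $\widehat C\setminus C$ and enters it must visit $C$ both before and afterwards, but chains do not repeat clusters.
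\end{proof}

\begin{center}
\fbox{\begin{minipage}{0.88\textwidth}
\textsc{SpanEmbed}$(G)$:
\begin{enumerate}\setlength{\itemsep}{0pt}
\item Compute $S$ and sample the skeleton $F$.
\item Independently sample the clusters and their parent edges.
\item For each outermost cluster $C$, let $T_C\gets\textsc{SpanEmbed}(G[\widehat C])$.
\item Return the union $T$ of $F$, the trees $T_C$, and the parent edges of the outermost clusters.
\end{enumerate}
\end{minipage}}
\end{center}

By Observation~\ref{obs:fill} the output is a spanning tree. Let $\cP$ denote the outcome of step~2. Call a vertex a \emph{portal} if it lies in $S$, or if it lies in a filled cluster and has a neighbor outside that filled cluster.

\begin{claim}\label{clm:portal}
For any two portals $x,y$,
\[
\E[d_T(x,y)\mid\cP]\le\alpha\, d_G(x,y)+2\alpha\kappa\,\bigl(h(x)+h(y)\bigr).
\]
\end{claim}
\begin{proof}
Follow the chain from $x$ to $\rho(x)$. By Observation~\ref{obs:fill}, it enters and leaves each of its clusters $C$ at vertices of $C$ that are outer in $G[\widehat C]$. These two vertices belong to the skeleton of the recursive call, so their expected distance in $T_C$ is at most $\alpha\diam(C)$. Hence
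\[
\E[d_T(x,\rho(x))\mid\cP]\le\alpha\lambda(x)\le\alpha\kappa\, h(x),
\]
and likewise for $y$. Since $F$ is independent of $\cP$,
\[
\E[d_F(\rho(x),\rho(y))\mid \cP]\le\alpha\, d_G(\rho(x),\rho(y))\le\alpha\bigl(\kappa h(x)+d_G(x,y)+\kappa h(y)\bigr).
\]
Adding the three bounds proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Put $c_0=\alpha(1+2\kappa)$ and $c=c_0+4\alpha\kappa\beta$. We prove two statements by induction on $|V(G)|$:
\begin{enumerate}
\item[(I)] if $u$ is outer, then $\E\,d_T(u,v)\le c_0\,d_G(u,v)$ for every $v$;
\item[(II)] $\E\,d_T(u,v)\le c\,\lay(u)\,d_G(u,v)$ for all $u,v$.
\end{enumerate}
Fix a shortest path $\pi$ from $u$ to $v$, and condition on $\cP$.

\medskip\noindent\textbf{Case 1: $\pi$ lies in one filled cluster.}
That filled cluster avoids $L_1\subseteq S$. By induction and~\eqref{eq:layers},
\begin{equation}\label{eq:case1}
\E[d_T(u,v)\mid\cP]\le c\,(\lay(u)-1)\,d_G(u,v).
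\end{equation}

\noindent\textbf{Case 2: it does not.}
If $u\in S$, let $x=u$. Otherwise let $\pi[u,x]$ be the longest prefix of $\pi$ inside the filled cluster of $u$. Define $y$ symmetrically from $v$. Both $x$ and $y$ are portals, and $u,x,y,v$ occur on $\pi$ in this order. If $u\notin S$, then $x$ is outer in its filled cluster, so (I) applies inductively to $x$ and $u$. The same holds for $y$ and $v$. With Claim~\ref{clm:portal} we obtain
\begin{equation}\label{eq:case2}
\E[d_T(u,v)\mid\cP]\le c_0\bigl(d_G(u,x)+d_G(y,v)\bigr)+\alpha\,d_G(x,y)+2\alpha\kappa\bigl(h(x)+h(y)\bigr).
\end{equation}

If $u$ is outer, then Case 2 always occurs, with $x=u$, $h(x)=0$, and $h(y)\le d_G(x,y)$. The right side of~\eqref{eq:case2} is then at most $c_0\,d_G(u,v)$. This proves (I).

For (II), let $\xi$ be the sum of $h(e)$ over the cut edges $e$ of $\pi$. Lemma~\ref{lem:clusters}(2) gives $\E\,\xi\le\beta\,d_G(u,v)$. In Case 2, each of $x,y$ lies in $S$ or is an end of a cut edge of $\pi$, so $h(x)+h(y)\le2\xi$. Combining~\eqref{eq:case1} and~\eqref{eq:case2},
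\[
\E\,d_T(u,v)\le\bigl(c\,(\lay(u)-1)+c_0+4\alpha\kappa\beta\bigr)\,d_G(u,v)=c\,\lay(u)\,d_G(u,v).\qedhere
\]
\end{proof}

\section{Creating the Clusters}\label{sec:clusters}

In this section we prove Lemma~\ref{lem:clusters}. Let $\beta_0,\eta$ be as in Lemma~\ref{lem:shortcut}, and put
\[
\Delta=\min\Bigl\{\frac\eps2,\frac1{8\eta+4}\Bigr\},\qquad \beta=\frac{\beta_0}{\Delta},\qquad \kappa=8\eta+5.
\]

\subsection{Step 1: Rescaling and partitioning}

For an edge $e$ with $h(e)>0$, let $\tilde w(e)=w(e)/h(e)$. Let $H$ be the graph on $V(G)\setminus S$ formed by the edges with $\tilde w(e)\le\Delta$, weighted by $\tilde w$. Our clusters are obtained by applying Lemma~\ref{lem:shortcut} to $H$ at scale $\Delta$.

Property 2 is trivial when $h(e)=0$. Every other edge outside $H$ has $\tilde w(e)>\Delta$; in particular, an edge with one end in $S$ has $\tilde w(e)\ge1$. So each edge with $h(e)>0$ is cut with probability at most $\beta_0\tilde w(e)/\Delta$, which is Property 2.

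If $e=xy$ is an edge of $H$ with $h(x)\ge h(y)$, then $h(y)\ge(1-\tilde w(e))h(x)\ge \exp(-2\tilde w(e))\,h(x)$. Consequently
\begin{equation}\label{eq:harnack}
d_H(v,x)\le1/4\quad\Longrightarrow\quad h(x)\le2h(v).
\end{equation}
An edge $e$ between two such vertices $x$ has $w(e)\le2h(v)\tilde w(e)$. Thus the cluster of $v$ has diameter at most $2\Delta h(v)\le\eps h(v)$ in $G$, which is Property 1.

\subsection{Step 2: Choosing the parent edges}

Contract the clusters. Define the \emph{cost} of a walk in the contracted graph to be the sum of the diameters of its clusters and the weights of its edges. For each cluster, take as parent edge the first edge of a cheapest walk to $S$. The minimum cost strictly decreases along parent edges, so chains are paths, and $\lambda(v)$ is the minimum cost from the cluster of $v$.

We prove $\lambda(v)\le\kappa h(v)$ by induction on $h(v)$. Let $v\notin S$, and let $v=v_0,v_1,\dots$ be a shortest path to $S$. Put $\tilde w_i=\tilde w(v_{i-1}v_i)$, so that $h(v_i)=(1-\tilde w_i)h(v_{i-1})$. Let $j$ be the first index with $\tilde w_1+\dots+\tilde w_j>\Delta$. It exists because the last edge has $\tilde w=1$. The progress $p=h(v)-h(v_j)$ satisfies
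\[
p\ge(1-e^{-\Delta})\,h(v)\ge\Delta h(v)/2.
\]
Since $d_H(v,v_{j-1})\le\Delta$, the clusters of $v$ and $v_{j-1}$ are joined by a path using at most $\eta$ edges of $H$. All vertices in the clusters of this path are within $H$-distance $(2\eta+1)\Delta\le1/4$ of $v$. By~\eqref{eq:harnack}, its cost is at most $(2\eta+1)\cdot2\Delta h(v)\le(8\eta+4)p$. The edge $v_{j-1}v_j$ has weight at most $p$. Hence
\[
\lambda(v)\le\kappa p+\lambda(v_j)\le\kappa p+\kappa h(v_j)=\kappa h(v).
\]
This completes the proof of Lemma~\ref{lem:clusters}.\qed

\section{Creating the Skeleton}\label{sec:skeleton}

Lemma~\ref{lem:skeleton} follows from the next lemma with $S=V(\Sigma)$.

\begin{lemma}\label{lem:sigma}
Every connected plane graph $G$ has a connected subgraph $\Sigma$, containing all outer vertices and edges, such that:
\begin{enumerate}
\item $d_\Sigma(x,y)\le139\,d_G(x,y)$ for all $x,y\in V(\Sigma)$;
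\item $\Sigma$ has a random spanning tree $F$ with $\E\,d_F(u,v)\le5\,w(uv)$ for every edge $uv$ of $\Sigma$.
\end{enumerate}
\end{lemma}

We use induction on the number of edges, and write $d=d_G$. Graphs with at most one edge are trivial. If the boundary walk of the outer face visits a vertex $z$ twice, then $G$ is the union of two smaller connected graphs that share only $z$, and $z$ is outer in both. We take the union of their subgraphs $\Sigma$ and of their trees. So assume that the outer face is bounded by a cycle $\partial G$.

\subsection{Step 1: Cutting off a strip}

Call a subpath of $\partial G$ \emph{slack} if its weight is more than three times the distance between its ends. If there is no slack subpath, take $\Sigma=\partial G$ and delete one edge, chosen with probability proportional to its weight. The two properties then hold with constants $3$ and $2$.

Otherwise let $B$ be a minimal slack subpath, with ends $a$ and $b$, and let $Q$ be a shortest $a$--$b$ path in $G$. Then
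\begin{equation}\label{eq:slack}
w(B)>3w(Q),\qquad d_B(x,x')\le3d(x,x')\quad\text{for all }x,x'\in V(B)\text{ with }\{x,x'\}\ne\{a,b\}.
\end{equation}
The path $Q$ contains no interior vertex $z$ of $B$, since otherwise $w(B)\le3d(a,z)+3d(z,b)=3w(Q)$. So $B\cup Q$ is a cycle. The \emph{strip} $G_B$ is the subgraph drawn in the closed disk bounded by this cycle. Let $G'$ be obtained from $G$ by deleting all vertices and edges of $G_B$ that are not in $Q$.

Because $B$ lies on the outer face, $G=G'\cup G_B$ and $G'\cap G_B=Q$. The graph $G'$ is connected and has fewer edges than $G$. Its outer face contains the open disk, so all edges of $Q$ and all edges of $\partial G$ outside $B$ are outer in $G'$. Since $Q$ is a shortest path, $d_{G'}$ agrees with $d$ on $V(G')$. Let $\Sigma'$ and $F'$ be given by induction for $G'$. Note that $Q\subseteq\Sigma'$.

\subsection{Step 2: Choosing the columns}

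For $x\in V(B)$ put $g(x)=d(x,Q)$. Select $a$ and $b$. Then scan the interior vertices of $B$ in nondecreasing order of $g$, and select $x$ if $d_B(x,x')>12g(x)$ for every previously selected $x'$. The selected vertices have two properties.
\begin{itemize}
\item \emph{Separation.} Distinct selected vertices satisfy $d_B(x,x')>12\max\{g(x),g(x')\}$.
\item \emph{Covering.} For every $x\in V(B)$ there is a selected $x^*$ with $g(x^*)\le g(x)$ and $d_B(x,x^*)\le12g(x)$.
\end{itemize}
The \emph{column} $\Gamma_x$ of a selected vertex $x$ is a shortest path from $x$ to $Q$. It lies in the strip and meets $Q$ only in its last vertex. The columns of $a$ and $b$ are single vertices. Let the \emph{ladder} $\Lambda$ be the union of $B$, $Q$, and the columns.

\begin{claim}\label{clm:columns}
Let $x\notin\{a,b\}$ be selected and let $z\in\Gamma_x$.
\begin{enumerate}
\item $d(x,z)\le2\,d(z,x')$ for every $x'\in V(B)$.
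\item $d(z,z')\ge2g(x)$ for every vertex $z'$ of any other column.
\end{enumerate}
In particular, the columns are disjoint, and $\Gamma_x$ meets $B$ only in $x$.
\end{claim}
\begin{proof}
We first show that
\begin{equation}\label{eq:localmin}
g(x)\le g(x')+d_B(x,x')/12\qquad\text{for every }x'\in V(B).
\end{equation}
Let $x^*$ be the selected vertex covering $x'$. If $x^*=x$, then $g(x)\le g(x')$. Otherwise separation gives $12g(x)<d_B(x,x^*)\le d_B(x,x')+12g(x')$.

Now put $t=d(x,z)$ and $t'=d(z,x')$. Then $g(x')\le t'+g(x)-t$. By~\eqref{eq:localmin} and~\eqref{eq:slack}, we get $t\le t'+(t+t')/4$, and so $t\le2t'$.

For the second item, let $z'\in\Gamma_{x'}$. By~\eqref{eq:slack} and separation,
\[
d(z,z')\ge d(x,x')-g(x)-g(x')\ge d_B(x,x')/3-d_B(x,x')/6\ge2g(x).\qedhere
\]
\end{proof}

\begin{claim}\label{clm:ladder}
$d_\Lambda(x,y)\le139\,d(x,y)$ for all $x,y\in V(\Lambda)$.
\end{claim}
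\begin{proof}
Put $\delta=d(x,y)$. We first prove the bound $27\delta$ for $x,y\in V(B\cup Q)$. If both lie on $Q$, or both lie on $B$, this follows from the choice of $Q$ and from~\eqref{eq:slack}. Let $x\in V(B)$ and $y\in V(Q)$, so that $g(x)\le\delta$. Walking along $B$ to the selected vertex covering $x$ and then down its column, we reach $Q$ within length $13\delta$. The remaining distance to $y$ along $Q$ is at most $14\delta$.

Now let $x,y$ be arbitrary. If they lie on a common column, then $d_\Lambda(x,y)=\delta$. Otherwise each of them is within $\Lambda$-distance $2\delta$ of $B\cup Q$. Indeed, let $x$ be an interior vertex of a column. If $y\in V(B)$, use Claim~\ref{clm:columns}(1). If $y\in V(Q)$, the part of the column from $x$ to $Q$ has length at most $\delta$. If $y$ lies on another column, use Claim~\ref{clm:columns}(2). The two resulting vertices of $B\cup Q$ are at distance at most $5\delta$ in $G$. Hence $d_\Lambda(x,y)\le4\delta+27\cdot5\delta=139\delta$.
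\end{proof}

Let $a=x_0,x_1,\dots,x_m=b$ be the selected vertices in their order along $B$, and let $y_i\in V(Q)$ be the last vertex of $\Gamma_{x_i}$. Put $g_i=g(x_i)$, $B_i=B[x_{i-1},x_i]$, and $\ell_i=w(B_i)$. The slack of $B$ turns out to be shared among all the $B_i$.

\begin{claim}\label{clm:brick}
For $1\le i\le m$ we have $g_{i-1}+g_i\le\ell_i/6$ and $d_Q(y_{i-1},y_i)\le\ell_i/2$.
\end{claim}
\begin{proof}
The first bound follows from separation. Put $p_j=d_B(a,x_j)$ and $q_j=d_Q(a,y_j)$. For $0<j<m$, applying~\eqref{eq:slack} on each side of $x_j$ gives
\[
p_j\le3(q_j+g_j),\qquad w(B)-p_j\le3\bigl(w(Q)-q_j+g_j\bigr).
\]
Since $w(B)>3w(Q)$, it follows that $|p_j-3q_j|\le3g_j$. This also holds for $j=0$. For $j=m$ we have $3q_m\le p_m$ and $q_m\ge q_{m-1}$. Thus for every $i$,
\[
|q_i-q_{i-1}|\le\ell_i/3+g_{i-1}+g_i\le\ell_i/2.\qedhere
\]
\end{proof}

\subsection{Step 3: Construction of the tree}

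Let $\Sigma=\Sigma'\cup\Lambda$. It contains $\partial G$. Property 1 holds for two vertices of $\Sigma'$ by induction, and for two vertices of $\Lambda$ by Claim~\ref{clm:ladder}. A shortest path from $\Lambda$ to $\Sigma'$ meets $Q\subseteq\Lambda\cap\Sigma'$, and splitting it there gives the remaining case.

To form $F$, add to $F'$ all columns and all edges of $B$ except one from each $B_i$. The omitted edge of $B_i$ is $e$ with probability $w(e)/\ell_i$, independently of $F'$. By Claim~\ref{clm:columns}, $F$ is a spanning tree of $\Sigma$. Property 2 is inherited for edges of $\Sigma'$ and is trivial for column edges. If an edge $uv$ of $B_i$ is omitted, its ends are joined through the rest of $B_i$, two columns, and the path in $F'$ from $y_{i-1}$ to $y_i$. Since $Q\subseteq\Sigma'$, the last path has expected length at most $5\,d_Q(y_{i-1},y_i)$. By Claim~\ref{clm:brick},
\[
\E\,d_F(u,v)\le w(uv)+\frac{w(uv)}{\ell_i}\Bigl(\ell_i+\frac{\ell_i}6+\frac{5\ell_i}2\Bigr)\le5\,w(uv).
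\]
This completes the proof of Lemma~\ref{lem:sigma}, and with it the proofs of Theorems~\ref{thm:main} and~\ref{thm:pairs}.\qed

\section{Extension to Minor-Closed Families}

We now prove Theorem~\ref{thm:char}. The implication (i)$\Rightarrow$(ii) is trivial, and (ii)$\Rightarrow$(iii) is the diamond lower bound of~\cite{GNRS04}. It remains to prove (iii)$\Rightarrow$(i).

Let $\sigma(G)$ be the least $s\ge1$ such that, for all positive weights, each component of $G$ has a random spanning tree with distortion at most $s$. For a family, take the supremum. We allow multigraphs, and we say that one belongs to a family if its underlying simple graph does.

\begin{observation}\label{obs:sigma}
\begin{enumerate}
\item $\sigma(G)$ depends only on which edge sets of $G$ form cycles, and it is the maximum of $\sigma$ over the blocks of $G$.
\item If $H$ is a minor of $G$, then $\sigma(H)\le\sigma(G)$. Loops and parallel edges do not change $\sigma$.
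\item If a weighted graph $G$ has a $t$-spanner $H$, that is, a spanning subgraph with $d_H\le t\,d_G$, then $G$ has a random spanning tree with distortion at most $t\,\sigma(H)$.
\end{enumerate}
\end{observation}
\begin{proof}
The tree path between the ends of a non-tree edge is the rest of its fundamental cycle. This gives the first item, and the third is immediate. For the second, let $e$ be an edge that is neither a loop nor a bridge. If $e\in T$, then $e$ lies on the tree path of another edge. Hence $\Pr[e\in T]\to0$ as $w(e)\to\infty$. Similarly, $\Pr[e\notin T]\to0$ as $w(e)\to0$. The limiting distributions serve for $G-e$ and $G/e$. Among parallel edges it suffices to keep a lightest one.
\end{proof}

Suppose that some minor-closed family satisfying (iii) has $\sigma=\infty$. By the graph minor theorem~\cite{RS04}, there is no infinite strictly decreasing sequence of minor-closed families. So we may fix a \emph{minimal} such family $\cG$:
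\[
\sigma(\cG)=\infty,\qquad\text{and}\qquad\sigma(\cG')<\infty\ \text{ for every minor-closed }\cG'\subsetneq\cG .
\]
Fix $r\ge5$ with $K_r\notin\cG$. Forests have $\sigma=1$, so $K_3\in\cG$. We will show that $\cG$ contains every diamond graph, contradicting (iii).

Given a model of a $2$-connected graph $X$, take a spanning tree of each branch set and one edge for each edge of $X$, and repeatedly delete vertices of degree one. We call the result a \emph{trimmed model}. It is $2$-connected, and it is a subdivision of $X$ if $X$ has maximum degree at most three.

For a $2$-connected graph $Y$, a \emph{$Y$-bead} is a $2$-connected graph that has $Y$ as a minor. To \emph{thread} a bead on an edge $uv$, delete the edge, add a disjoint bead, and join $u$ and $v$ by one edge each to two distinct vertices of the bead. A \emph{$Y$-necklace} is a cycle with $Y$-beads threaded on three of its edges. A \emph{theta graph} consists of two \emph{branch vertices} joined by three internally disjoint paths, its \emph{branches}. A \emph{$Y$-theta} is a theta graph with a $Y$-bead threaded on each branch.

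\begin{lemma}\label{lem:beads}
For every $2$-connected $Y\in\cG$, the family $\cG$ contains a $Y$-theta and a $Y$-necklace.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:char}, given Lemma~\ref{lem:beads}]
All two-terminal graphs below are symmetric in their terminals. Say that a graph \emph{offers} $Z$ if, for any two distinct vertices $x,y$, it has a model of $Z$ with $x$ and $y$ in the branch sets of the two terminals. Say that $Z$ is \emph{realized} if there is a $2$-connected $Y\in\cG$ such that every $Y$-bead offers $Z$. Since $Y$ is itself a $Y$-bead, this implies $Z\in\cG$. The edge $D_0$ is realized by $K_3$. We prove two rules:
\begin{enumerate}
\item[(S)] if $Z$ is realized, then so is $Z\ser Z$;
\item[(P)] if $Z\ser Z$ is realized, then so is $Z\para Z$.
\end{enumerate}
Applying (S) twice, and then (P) with $Z=D_k\ser D_k$, leads from $D_k$ to $D_{k+1}$. So these rules finish the proof.

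Let $Y$ witness the hypothesis of the rule. Let $Y'\in\cG$ be a $Y$-necklace for (S), or a $Y$-theta for (P). Every $Y'$-bead contains a $Y$-necklace, respectively a $Y$-theta, $N$ as a subgraph. To see this, trim the models of the three beads of $Y'$. The two edges attached to a bead end in different branch sets, so they extend to distinct vertices of its trimmed model, and all vertices of $Y'$ outside the beads have degree at most three. By Menger's theorem, any two vertices of the $Y'$-bead are joined to $N$ by disjoint paths. It therefore suffices to show that $N$ offers the required graph. Let $x,y\in V(N)$ be distinct.

For (S), suppose first that $x$ and $y$ lie in the same bead. Link them inside it, by disjoint paths, to its two points of attachment, and go around through the other two beads. Otherwise there are two ways around the necklace from $x$ to $y$. Each bead is crossed, between two distinct vertices, by at least one of them. So one of the two ways crosses two beads. In both cases we obtain $Z\ser Z$.

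For (P), let $a,b$ be the branch vertices. Each branch contains $Z\ser Z$, and hence $Z$, between $a$ and $b$. If $x$ and $y$ lie on a common branch, link them to $\{a,b\}$ by disjoint paths in that branch, and use the other two. Otherwise suppose that they are interior to the first and second branches. Extend the model of $Z\ser Z$ in the first branch so that it covers $x$, and contract a copy of $Z$ that contains $x$. This leaves a model of $Z$ in which $x$ lies with a branch vertex, say $a$. Join $y$ to $b$ inside the second branch, avoiding $a$, and take the other copy of $Z$ from the third branch.
\end{proof}

The rest of this section proves Lemma~\ref{lem:beads}.

\subsection{Step 1: Self-similarity}

\begin{lemma}\label{lem:product}
In the setting of Lemma~\ref{lem:clusters}, let $H$ be the minor of $G$ obtained by contracting each set $\rho^{-1}(z)$, $z\in S$. Suppose that in every outcome $\sigma(H)\le s'$ and $\sigma(G[C])\le s$ for all clusters $C$. Then $G$ has a random spanning tree with distortion at most $(2+4\kappa\beta)ss'$.

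In particular, if $a$ is a vertex of a graph $G$ and $G-a$ is $K_r$-minor-free, then $\sigma(G)=O_r(\sigma(G-a))$.
\end{lemma}
\begin{proof}
Put $w'(uv)=\lambda(u)+w(uv)+\lambda(v)$. Given the clusters, independently sample a spanning tree of each cluster under $w$, and a spanning tree of $H$ under $w'$. Together with the parent edges they form a spanning tree $T$ of $G$.

Condition on the clusters. For every $u$, the expected length of the path in $T$ from $u$ to $\rho(u)$ is at most $s\lambda(u)$. So an edge $e$ of the tree of $H$ corresponds to a path in $T$, between two vertices of $S$, of expected length at most $s\,w'(e)$. A cut edge $e=uv$ therefore has expected tree distance at most
\[
s\bigl(\lambda(u)+\lambda(v)\bigr)+ss'w'(e)\le2ss'\bigl(w(e)+2\kappa h(e)\bigr).
\]
An uncut edge has expected tree distance at most $s\,w(e)$. Lemma~\ref{lem:clusters}(2) now gives the bound. For the last statement, apply this to the component of $a$, with $S=\{a\}$, $\eps=1/2$, and $r+1$ in place of $r$.
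\end{proof}

\begin{lemma}\label{lem:selfsimilar}
Let $X,Y\in\cG$, where $Y$ is connected and has an edge. Then some $2$-connected $G\in\cG$ has a model of $X$ in which every branch set contains $Y$ as a minor.
\end{lemma}
\begin{proof}
Suppose not. By minimality, $\sigma$ is bounded by some $s$ on the $Y$-minor-free graphs of $\cG$, and by some $s'$ on the $X$-minor-free ones. Let $G\in\cG$ be $2$-connected and weighted, and assume that it has a $Y$-minor.

Consider all connected vertex sets $M$ such that $G[M]$ has a $Y$-minor, and put $\delta(M)=\max_{x,y\in M}d_G(x,y)>0$. Start with $S=\emptyset$ and scan these sets in nondecreasing order of $\delta$. Whenever $d_G(M,S)>(\kappa+1)\delta(M)$, \emph{select} $M$ and add one vertex $z_M\in M$ to $S$. At the end, every $M$ satisfies $d_G(M,S)\le(\kappa+1)\delta(M)$.

Apply Lemma~\ref{lem:clusters} with $\eps=1/(\kappa+2)$. No cluster contains one of the sets $M$, since that would give $\delta(M)\le\eps\,d_G(M,S)<\delta(M)$. So all clusters are $Y$-minor-free.

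Let $M$ be selected and $v\in M$. Then $d_G(v,\rho(v))\le\kappa h(v)\le\kappa\,\delta(M)$. Every vertex of $S$ added before $z_M$ is farther than $(\kappa+1)\delta(M)$ from $v$. Every vertex added later is farther than $(\kappa+1)\delta(M)$ from $z_M$, and so farther than $\kappa\,\delta(M)$ from $v$. Hence $\rho(v)=z_M$, that is, $M\subseteq\rho^{-1}(z_M)$. Every vertex of the minor $H$ thus represents a set with a $Y$-minor. By our assumption, $H$ is $X$-minor-free.

Lemma~\ref{lem:product} gives $\sigma(G)=O_r(ss')$. Since $\sigma$ is determined by blocks, $\sigma(\cG)<\infty$, a contradiction.
\end{proof}

We record two consequences. First, $\cG$ contains all stars. Indeed, apply the lemma with $X=K_{1,t}$ and $Y=K_3$. In the branch set of each leaf, extend the branch set of the center along a path until it first meets a cycle. The two neighboring vertices on that cycle become leaves, so $K_{1,2t}\in\cG$.

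Second, if $X\in\cG$, then $\cG$ contains the graph $X^+$ obtained by attaching a new leaf to every vertex of $X$. Indeed, apply the lemma with $Y=K_{1,t}$ and $t>|V(X)|$. Each branch set has a spanning tree with at least $t$ leaves. One of these is not an end of any edge chosen to represent $X$, and we split it off.

\subsection{Step 2: Attaching beads}

\begin{lemma}\label{lem:handles}
Let $X,Y\in\cG$ be $2$-connected. There is a trimmed model $U$ of $X$, and for each $v\in V(X)$ a \emph{foot} $u_v$ in the branch set of $v$ and a vertex $\psi(v)\in V(U)\setminus\{u_v\}$, with the following property. Call $I\subseteq V(X)$ \emph{independent} if $\psi(v)\ne u_{v'}$ for all $v,v'\in I$. For every independent $I$, the family $\cG$ contains a graph obtained from $U$ by adding new edges $e_v=u_v\psi(v)$, $v\in I$, and threading a $Y$-bead on each of them.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:selfsimilar} to $X^+$ and $Y$, obtaining a $2$-connected $G\in\cG$. Let $U$ be the trimmed model of $X\subseteq X^+$. The branch set of the leaf at $v$ contains a $Y$-bead $M_v$. It is joined to a vertex $u_v$ of $U$ by a path through the branch set of $v$. This gives disjoint connected sets $A_v\subseteq V(G)\setminus V(U)$, where $A_v$ contains $M_v$ and is adjacent to $u_v$. Enlarge these sets as much as possible, keeping them disjoint, connected, and outside $U$. Then every neighbor of $A_v$ lies in $U$ or in another set $A_{v'}$.

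By $2$-connectivity there are two disjoint paths from $M_v$ to $V(G)\setminus A_v$, with their interior vertices in $A_v\setminus V(M_v)$. We may assume that one of them ends at $u_v$. Otherwise, walk from $u_v$ through $A_v$ until first meeting $M_v$ or one of the paths, and reroute. If the other path ends in $U$, let $\psi(v)$ be its end. If it ends in $A_{v'}$, let $\psi(v)=u_{v'}$.

Given an independent set $I$, contract $A_v$ into $u_v$ for every $v\notin I$. For $v\in I$, keep the bead $M_v$ and contract its two paths to single edges. By independence these edges end at $u_v$ and $\psi(v)$. Deleting everything else outside $U$ gives the required minor of $G$.
\end{proof}

\subsection{Step 3: Finding a theta}

The greedy spanner~\cite{ADDJS93} gives every weighted graph a $14$-spanner of girth at least $16$. A triangle-free graph with no subdivision of $K_{2,3}$ is outerplanar, and outerplanar graphs have bounded $\sigma$ by Theorem~\ref{thm:main}. Since $\sigma(\cG)=\infty$, Observation~\ref{obs:sigma}(3) shows that $\cG$ contains a subdivision $X$ of $K_{2,3}$ of girth at least $16$.

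Apply Lemma~\ref{lem:handles} to $X$ and $Y$. Then $U$ is a theta graph. Call its branch vertices $a,b$ and its branches $Q_0,Q_1,Q_2$, where $Q_0$ has an interior foot $u_v$, and $Q_1$ and $Q_2$ each have at least seven interior feet. It suffices to find an independent set of three new edges that lie on the three different branches of some theta graph.

Let $P$ be a subpath of the interior of $Q_1$ or $Q_2$ that contains three feet. Suppose that the new edges at these feet all end outside $P$. Then they are independent, and they join the two disjoint connected graphs $P$ and $U-V(P)$. This gives the required theta graph. So we may assume that every such $P$ has a \emph{detour}, meaning a new edge with both ends on $P$.

If $\psi(v)\in V(Q_0)$, reroute $Q_0$ through $e_v$, and reroute each of $Q_1,Q_2$ through a detour in its interior. Otherwise, by symmetry, $z=\psi(v)$ is interior to $Q_1$, and $Q_1[a,z]$ has at least three interior feet. Consider the theta graph with branch vertices $a,z$ and branches
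\[
Q_0[a,u_v]+e_v,\qquad Q_1[a,z],\qquad Q_2\cup Q_1[b,z].
\]
Reroute the last two through detours in the interiors of $Q_1[a,z]$ and $Q_2$. In both cases the three new edges are pairwise disjoint, and hence independent. So $\cG$ contains a $Y$-theta.

\subsection{Step 4: Finding a necklace}

Suppose that $\cG$ contains no $Y$-necklace. We will bound $\sigma(X)$ uniformly over all $2$-connected $X\in\cG$, which is a contradiction.

\paragraph{Marking every branch set.}
Let $n=|V(X)|$. Lemma~\ref{lem:selfsimilar}, applied to $X$ and $K_{1,n}$, gives a $2$-connected $X'\in\cG$ with a model of $X$ whose branch sets have more than $n$ vertices each. We may assume that they partition $V(X')$. Apply Lemma~\ref{lem:handles} to $X'$ and $Y$, and pick one vertex from each of these $n$ branch sets, uniformly and independently. For each picked $v$, the probability that $\psi(v)$ is the foot of a picked vertex is less than $1/n$. So some choice $I$ is independent.

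Put $R=\{e_v:v\in I\}$ and $W=U+R$. Then $W$ is a $2$-connected multigraph in $\cG$, and:
\begin{itemize}
\item no cycle of $W$ contains three edges of $R$, as $\cG$ has no $Y$-necklace;
\item $W$ has a model of $X$ that covers $V(W)$, in which every branch set contains an end of an edge of $R$.
\end{itemize}

\paragraph{Decomposing.}
By Tutte's decomposition~\cite{Tutte66}, $W$ is the $2$-sum of a tree of \emph{parts}. Each part is a simple $3$-connected graph, a cycle, or a set of parallel edges. Adjacent parts share a \emph{virtual edge} and its two ends, and the virtual edges are deleted in the sum. For any edge of $W$ beyond a virtual edge, that side contains a path through it joining the ends of the virtual edge.

Let $\cT$ be the smallest subtree that contains all parts with an edge of $R$. For $N\in\cT$, let $R_N$ consist of the edges of $R$ in $N$ and the virtual edges that $N$ shares with its neighbors in $\cT$. Each of these virtual edges has an edge of $R$ beyond it. So no cycle of $N$ contains three edges of $R_N$. We claim that $N$ has one of two types:
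\begin{itemize}
\item \emph{star}: all edges of $R_N$ share a vertex $a_N$;
\item \emph{small}: $|R_N|=2$, or $|R_N|=3$ and $R_N$ is an edge cut of $N$.
\end{itemize}
This is clear for cycles and for parallel edges, so let $N$ be $3$-connected. Suppose that $xy,yz\in R_N$. Since $N-y$ is $2$-connected, each of its edges lies on an $x$--$z$ path in $N-y$. Hence every edge of $R_N$ contains $y$. Otherwise $R_N$ is a matching. By a theorem of Lov\'asz~\cite[Problem~6.67]{Lovasz79}, three disjoint edges of a $3$-connected graph lie on a common cycle unless they form an edge cut. If $|R_N|\ge4$, the symmetric difference of two such cuts sharing two edges would be a cut of size two. This proves the claim.

\paragraph{Contracting.}
Let $N^+$ be the $2$-sum of $N$ with all parts outside $\cT$ that hang from it. A vertex of $N^+$ that is not an end of an edge of $R_N$ belongs to no other graph $N'^+$, and it meets no edge of $R$. It is therefore joined to an end of $R_N$ by a path of $N^+$ inside its branch set. Contract a forest of such paths, with exactly one end of $R_N$ in each of its trees. This gives a graph $\overline N$ whose vertices are precisely the ends of $R_N$.

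The $2$-sum $\overline W$ of the graphs $\overline N$ still has $X$ as a minor. Each $\overline N$ is a minor of $W$, and no cycle of $\overline N$ contains three edges of $R_N$. If $R_N$ is an edge cut of $N$, it is also one of $\overline N$.

Let $\cG'$ consist of the graphs that belong to $\cG$ after a new vertex adjacent to all others is added. This is a minor-closed subfamily of $\cG$ that omits the largest complete graph of $\cG$. Hence $\sigma(\cG')<\infty$. If $N$ is a star part, then $a_N$ is adjacent to all other vertices of $\overline N$, so $\overline N-a_N\in\cG'$.

\paragraph{Turning small parts into stars.}
Fix weights on $\overline W$. If $N$ is small, then $\overline N$ has at most six vertices. Replace its edges outside $R_N$ by a minimum spanning forest of those edges. Doing this in all small parts gives a $5$-spanner $W'$ of $\overline W$.

A reduced small part becomes a forest after deleting two edges of $R_N$. Its blocks are therefore edges, cycles, or theta graphs. A cycle block contains at most two edges of $R_N$. If a theta block contains three, they lie on different branches. We may permute the edges along a cycle or along a branch, and reglue the blocks at other vertices, without changing which edge sets form cycles. In this way we bring all edges of $R_N$ to a common vertex $a_N$. The part minus $a_N$ is planar and has $2$-outerplanar blocks, so its value of $\sigma$ is $O(1)$.

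\paragraph{Merging the centers.}
The cycles of a $2$-sum are determined by the cycles of its parts, and do not depend on which way the ends of a virtual edge are identified~\cite{Whitney33}. Every virtual edge shared by $N,N'\in\cT$ now contains $a_N$ in one part and $a_{N'}$ in the other. So we can glue the parts in such a way that all the vertices $a_N$ become a single vertex $a$.

The resulting graph $W^*$ has the same cycles as $W'$. Every block of $W^*-a$ lies in a single part with $a_N$ removed. Hence $W^*-a$ is $K_r$-minor-free, and $\sigma(W^*-a)\le\max\{\sigma(\cG'),O(1)\}$. By Lemma~\ref{lem:product}, $\sigma(W')=\sigma(W^*)$ is at most a constant $s$ that depends only on $\cG$. As the weights on $\overline W$ were arbitrary, Observation~\ref{obs:sigma} gives
\[
\sigma(X)\le\sigma(\overline W)\le5s .
\]
This contradicts $\sigma(\cG)=\infty$, and completes the proofs of Lemma~\ref{lem:beads} and Theorem~\ref{thm:char}.\qed

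\end{document}
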